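\documentclass[10pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\newcommand*{\eps}{\varepsilon}
\newcommand*{\R}{\mathbb{R}}
\newcommand*{\T}{\mathbb{T}}
\newcommand*{\Id}{\mathrm{Id}}
\newcommand*{\supp}{\mathrm{supp}\,}

\begin{document}

\title{Measure-valued solutions are unavoidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that DiPerna's measure-valued solutions cannot be eliminated from the theory of systems of conservation laws, even in one space dimension and in the presence of $L^\infty$ bounds. We construct a strictly hyperbolic system, with smooth globally Lipschitz flux and uniformly convex entropy, and a bounded initial datum which has a global bounded admissible measure-valued solution but no entropy solution, bounded or not, on any time interval. The measure-valued solution is generated by uniformly bounded exact solutions whose initial data converge uniformly.

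As a consequence, for this datum no consistent entropy-stable approximation has a strongly convergent subsequence.
\end{abstract}

\maketitle

\section{Introduction}

Measure-valued solutions were proposed by DiPerna \cite{DP85} as an intermediate step towards the existence of entropy solutions. A uniformly bounded sequence of approximate solutions always generates one, and one then hopes to show that it consists of Dirac masses. This programme succeeds for scalar equations and for many systems of two equations \cite{Tartar,DP83}. For larger systems the general existence theory is confined to one space dimension and to data of small total variation (see \cite{Glimm,BB} and the survey \cite{BressanSurvey}). Brenier, De Lellis and Sz\'ekelyhidi \cite{BDS} proved that, for any system with a strictly convex entropy, an admissible measure-valued solution is atomic as long as a Lipschitz solution exists.

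This leaves the question whether measures are ever really needed, or only reflect the lack of a good construction. On the basis of computations, Fjordholm, K\"appeli, Mishra and Tadmor \cite{FKMT} argued that an existence theory has to go beyond functions. However, the failure of a particular approximation to converge does not settle the matter, since a solution might be found in another way. This is what happens for the incompressible Euler equations, the other subject of \cite{BDS}: Demmel and Wiedemann \cite{DW} have recently used convex integration to obtain an admissible weak solution for every $L^2$ datum. Convex integration can also produce entropy solutions in one dimension \cite{Krupa}. Examples of blow-up such as \cite{Jenssen,BJ} do not settle it either, because what fails in them is an a priori bound.

In this paper we show that measures are needed. We exhibit a strictly hyperbolic system with a uniformly convex entropy, and a bounded datum for which the first half of DiPerna's programme works as well as one could wish: the datum is a uniform limit of data having global solutions which are uniformly bounded and conserve entropy. Nevertheless it has no entropy solution, for however short a time. The flux is globally Lipschitz, so that the problem makes sense in $L^2_{loc}$, and solutions are excluded in this whole class. Thus an $L^\infty$ estimate and a convex entropy together do not imply existence. The system is built for the purpose, and the datum is neither small nor of bounded variation. We make no claim about the systems of continuum physics.

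The argument is an infinite regress. One component of the unknown is stationary and describes a layered medium. In this medium we place infinitely many \emph{gates}, which accumulate at the origin. The $n$-th gate receives a number $\eps_n$. If $\eps_n\le0$ it sends a wave packet to infinite frequency, so that entropy is lost, whereas if $\eps_n>0$ the solution stays Lipschitz. A \emph{detector} then measures what is left of the packet and produces $\eps_{n-1}$. We arrange that $\eps_{n-1}>0$ in both cases, and that $\eps_{n-1}\le\eps_n/2$ in the second. No bounded sequence has these properties. The tool which forces an arbitrary entropy solution to obey this rule is weak-strong uniqueness.

A regress of this kind is known in logic as Benardete's paradox, and Bressan and Nguyen \cite{BN} used one to prove non-existence for sticky particles. Ill-posedness through finely tuned mixing goes back to Bressan's two-dimensional example \cite{Bressan03}. Our cascade uses three-wave interactions, whose destabilizing effect on conservation laws was shown in \cite{JMR}. Triads with Fibonacci frequencies appear in the model of \cite{VSF}, and the idea of assembling an equation from gates is borrowed from Tao \cite{Tao}. The results are stated in Section \ref{s:main}. Sections \ref{s:layers} and \ref{s:cascade} treat layered systems and the cascade, Section \ref{s:constr} defines the example, and Section \ref{s:proof} completes the proof.

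\section{Entropy solutions and measure-valued solutions}\label{s:main}

We consider the Cauchy problem
\begin{equation}\label{e:CL}
\partial_tU+\partial_xF(U)=0,\qquad U(0,\cdot)=U_0,
\end{equation}
where $F:\R^k\to\R^k$ is smooth and Lipschitz. We assume that there is a smooth pair $(\eta,q)$ of quadratic growth with $D\eta\,DF=Dq$.

\begin{definition}\label{d:sol}
A map $U\in L^2_{loc}([0,T[\times\R;\R^k)$ is an entropy solution of \eqref{e:CL} if
\begin{align*}
\iint\big[\partial_t\psi\,U+\partial_x\psi\,F(U)\big]\,dxdt+\int\psi(0,x)U_0\,dx&=0,\\
\iint\big[\partial_t\psi\,\eta(U)+\partial_x\psi\,q(U)\big]\,dxdt+\int\psi(0,x)\eta(U_0)\,dx&\ge0
\end{align*}
for every nonnegative $\psi\in C^\infty_c([0,T[\times\R)$. A bounded admissible measure-valued solution is a measurable family $\nu_{t,x}$ of probability measures, supported in a fixed compact set, which satisfies the same relations with $U,F(U),\eta(U),q(U)$ replaced by their $\nu_{t,x}$-averages.
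\end{definition}

The barycenter of $\nu$ then has a representative which is weakly$^*$ continuous in time, so the second notion is that of \cite{BDS}.

\begin{theorem}\label{t:main}
For $k=10$ there are smooth $F,\eta,q$ and a compactly supported $U_0\in L^\infty(\R;\R^{k})$ with the following properties.
\begin{itemize}
\item[(a)] $DF$ is bounded and has real, uniformly separated eigenvalues, and $c\,\Id\le D^2\eta\le C\,\Id$ on $\R^k$ for some $c,C>0$.
\item[(b)] There are entropy solutions $U^N$ on $[0,\infty[\times\R$ which satisfy the entropy equality, with $\sup_N\|U^N\|_\infty<\infty$ and $\|U^N(0,\cdot)-U_0\|_\infty\to0$. A subsequence generates a global bounded admissible measure-valued solution of \eqref{e:CL}.
\item[(c)] There is no $T>0$ for which \eqref{e:CL} has an entropy solution. The same is true for any $L^2_{loc}$ datum which coincides with $U_0$ near $x=0$.
\end{itemize}
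\end{theorem}

In particular the data without solution are dense in $L^2(\R)$. Since Definition \ref{d:sol} is stable under strong convergence, we also obtain the following.

\begin{corollary}
Every bounded admissible measure-valued solution with datum $U_0$ fails to be a Dirac mass on a subset of positive measure of each strip $]0,T[\times\R$. No sequence which satisfies the relations of Definition \ref{d:sol} up to vanishing errors has a subsequence converging in $L^2_{loc}([0,T[\times\R)$. This applies to the solutions of $\partial_tU+\partial_xF(U)=\delta\,\partial_x^2U$, $U(0,\cdot)=U_0$, as $\delta\downarrow0$.
\end{corollary}

\section{Layered systems}\label{s:layers}

We write $V=(\sigma,w,y,z)\in\R\times\R\times\R\times\R^6$ and $V'=(w,y,z)$. Fix $\beta\in C_c^\infty(]-2,2[;[0,1])$ with $\beta=1$ on $[-1,1]$. For a small $\kappa>0$ set
\begin{equation}\label{e:q}
h(\sigma)=\kappa\sigma^2\beta(\sigma),\qquad q(V)=\frac{|V|^2}{2}-\frac{\beta(w)w^2}{2}\,\frac{h(\sigma)}{1+h(\sigma)},\qquad W=\nabla q(V).
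\end{equation}
Then $D^2q=\Id+O(\kappa)$ and $q\ge\sigma^2/2$. We write $W=(W_\sigma,W')$ with $W'=(\theta,y,z)$. Observe that
\begin{equation}\label{e:WV}
W=V\ \text{ if }\sigma w=0,\qquad\qquad w=(1+h(\sigma))\,\theta\ \text{ if }|w|\le1.
\end{equation}
Let $\Pi(a,W)$ be a smooth function on $\R\times\R^9$, and let $\nabla$ and $D^2$ act on $W$. We assume that
\begin{itemize}
\item[(P)] $\Pi(a,0)=0$, $\nabla\Pi(a,0)=0$, all derivatives of $\Pi$ in $(a,W)$ of order at least two are bounded, $\|D^2\Pi\|\le1/4$, and the eigenvalues of $D^2\Pi$ are separated by some $\delta_0>0$.
\end{itemize}
In the manner of Godunov \cite{Godunov} we define $U=(a,u)\in\R^{10}$ and
\begin{equation}\label{e:system}
u=V+\nabla\Pi(a,W),\qquad F(U)=(0,V),\qquad \eta=q(V)+W\cdot\nabla\Pi-\Pi+\Lambda a^2 .
\end{equation}

\begin{lemma}\label{l:structure}
If $\kappa$ is small, depending only on $\delta_0$, and $\Lambda$ is large, then $(\eta,q)$ is an entropy pair for $F$ and Theorem \ref{t:main}(a) holds.
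\end{lemma}

\begin{proof}
The matrix $\partial u/\partial W=(D^2q)^{-1}+D^2\Pi$ is bounded and uniformly positive. Hence $W$ and $V$ are smooth Lipschitz functions of $U\in\R^{10}$. We have $d\eta=W\cdot du+(2\Lambda a-\partial_a\Pi)\,da$, which gives $D\eta\,DF=W\cdot dV=dq$. It also shows that $\partial_u^2\eta$ is bounded and uniformly positive, while $\partial_a\partial_u\eta$ and $\partial_a^2\eta-2\Lambda$ are bounded independently of $\Lambda$. So $\eta$ is uniformly convex for large $\Lambda$. The eigenvalues of $DF$ are $0$ and the reciprocals of those of $\Id+D^2\Pi\,D^2q$. The last matrix is similar to a symmetric one within $O(\kappa)$ of $\Id+D^2\Pi$.
\end{proof}

Let $U$ be an entropy solution with datum $(a_0,u_0)$. Then $a(t,x)=a_0(x)$, and in the coordinates $x$ and $\tau=t-x$ the remaining conditions read, for $0<t<T$,
\begin{equation}\label{e:L}
\partial_xV+\partial_\tau\nabla\Pi(a_0(x),W)=0,\qquad \partial_xq(V)+\partial_\tau\big(W\cdot\nabla\Pi-\Pi\big)\le0 .
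\end{equation}
From now on $x$ is the evolution variable, and $a_0$ selects the flux at each $x$. By \eqref{e:L}, $V(x,\cdot)$ is continuous in $x$ as a distribution in $\tau$.

\subsection{Weak-strong uniqueness}
We need a version of the relative entropy argument of Dafermos and DiPerna (see \cite{Dafermos,BDS}) which tolerates rough $a_0$ and, in one case, rough $\sigma$. A \emph{trapezoid} is a set $\Delta=\{x'<x<x'',\ |\tau-\tau'|<r-(x-x')\}$.

\begin{lemma}\label{l:ws}
Let $V\in L^2(\Delta)$ satisfy \eqref{e:L}, and let $\bar V$ solve the equation in \eqref{e:L} and coincide with $V$ for $x$ close to $x'$. Then $V=\bar V$ on $\Delta$ in each of the following cases:
\begin{itemize}
\item[(i)] $\bar V$ is Lipschitz;
\item[(ii)] $\Pi(a_0(x),\cdot)$ is independent of $W_\sigma$ for $x'<x<x''$, and $\bar W'$ is Lipschitz.
\end{itemize}
\end{lemma}

\begin{proof}
In case (i) let $Q$ be the Legendre transform of $q$. In case (ii) we have $\sigma=\bar\sigma=\sigma(\tau)$. We then subtract $\partial_x(\sigma^2/2)=0$ from the entropy inequality, write $W$ for $W'$, and let $Q(\tau,\cdot)$ be the Legendre transform of $V'\mapsto q(\sigma(\tau),V')-\sigma(\tau)^2/2$. In both cases
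$$\partial_x\nabla Q(W)+\partial_\tau\nabla\Pi(W)=0,\qquad \partial_x(W\cdot\nabla Q-Q)+\partial_\tau(W\cdot\nabla\Pi-\Pi)\le0,$$
where $Q$ does not depend explicitly on $x$, nor $\Pi$ on $\tau$. Set
$$Q_{rel}=Q(\bar W)-Q(W)-\nabla Q(W)\cdot(\bar W-W)$$
and define $\Pi_{rel}$ likewise. Since $\bar W$ is Lipschitz, we may multiply the equation by it. We find
$$\partial_xQ_{rel}+\partial_\tau\Pi_{rel}\le-\partial_x\bar W\cdot[\nabla Q(W)-\nabla Q(\bar W)]-\partial_\tau\bar W\cdot[\nabla\Pi(W)-\nabla\Pi(\bar W)].$$
Moreover $D^2Q(\bar W)\partial_x\bar W+D^2\Pi(\bar W)\partial_\tau\bar W=0$ a.e., and the third derivatives of $Q$ and $\Pi$ are bounded. So the right hand side is at most $C|W-\bar W|^2$. As $|\Pi_{rel}|\le|W-\bar W|^2/8\le Q_{rel}$, integration over the sections of $\Delta$ and Gronwall's lemma give $Q_{rel}=0$.
\end{proof}

\subsection{Linear layers}\label{s:linear}
Put $d=10^{-2}$, $\gamma=d/4$ and, in the coordinates $(\sigma,w,y,z^1,\dots,z^6)$,
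$$D=d\cdot\mathrm{diag}\,(0,-1,1,2,\dots,7),\qquad D'=D-2\gamma\,e_y\otimes e_y .$$
Let $B_1$ and $B_2$ be the conjugates of $D$ under the rotations by $\pi/4$ of the planes $(w,z^1)$ and $(w,y)$. Let $H$ be a conjugate of $D$ with orthonormal eigenvectors $e_w,b_1,\dots,b_8$, where $(b_i\cdot e_\sigma)^2=1/8$ for all $i$.

The symmetric matrices with simple spectrum and norm less than $1/8$ form a connected open set. We choose in it a smooth path $B(a)$, $|a|\le1$, such that
\begin{itemize}
\item $B=D$ on $[-\frac14,\frac14]$, and $B(a)e_\sigma=0$ for $a\le0$;
\item $B$ takes the values $B_1,B_2$ on $[-\frac34,0]$ and the values $-D,\pm D',H$ on $[0,\frac34]$.
\end{itemize}
Let $\alpha\in C_c^\infty(\R;[-1,1])$ satisfy $a\,\alpha(a)\ge0$, and $\alpha(a)=a$ for $|a|\le\frac34$. Let $\lambda\in C_c^\infty([0,\infty[;[0,1])$ equal $1$ on $[0,2]$. Define
$$\Pi_0(a,W)=\tfrac12\,W\cdot B\big(\alpha(a)\lambda(r)\big)W,\qquad r=|W|\ \text{ if }a\ge0,\quad r=|W'|\ \text{ if }a<0 .$$
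Taking for $\lambda$ a slowly varying function of $\log r$, we make $r|\lambda'|+r^2|\lambda''|$, and with it $D^2\Pi_0-B(\alpha\lambda)$, as small as we like. Hence (P) holds for $\Pi_0$, and its conditions on $D^2\Pi$ hold with a fixed $\delta_0$ for all $C^2$-small perturbations of $\Pi_0$. This fixes $\kappa$. The final $\Pi$ will be such a perturbation, equal to $\Pi_0$ unless $0<a<\frac14$.

For any of the matrices $B$ just listed, a \emph{$B$-layer} is an interval on which $a_0$ takes the corresponding constant value, with $a_0=0$ for $D$. There the flux in \eqref{e:L} is $BW$ as long as $|W|\le2$. In $D$-, $B_1$- and $B_2$-layers $\Pi$ is independent of $W_\sigma$, and only $|W'|\le 2$ is needed.

In a $D$-layer the flux is $DW$ for all $W$. Thus, for any weak solution, each of $\sigma,y,z^i$ is constant along lines $\tau-d_ix=\mathrm{const}$, where $d_i$ is the relevant entry of $D$. By \eqref{e:WV} the remaining equation is solved by
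\begin{equation}\label{e:theta}
\theta(x,\tau)=G\Big(\tau+d\,x+\int^\tau h(\sigma)\Big)
\end{equation}
for any Lipschitz $G$ with $|G|\le1/2$. So a $w$-wave travels to the left, and is delayed by $\int h(\sigma)\,d\tau$ when it crosses a $\sigma$-wave.

\section{A cascade with a threshold}\label{s:cascade}

In this section $\sigma=w=0$, and the unknown is $Y=(y,z)\in\R^7$. We identify $z$ with $(z_1,z_2,z_3)\in\mathbb{C}^3$, the indices being taken modulo $3$, and write $\T=\R/2\pi\mathbb{Z}$.

We first fix the data. For $|\eps|\le1/2$ and $L=200$ let
\begin{equation}\label{e:y}
y_\eps(\tau)=f(\tau)+f(\tau-L)+g(\tau+\eps)-2g(\tau+\eps-L)+g(\tau+\eps-2L).
\end{equation}
Here $f=f_0-Mg'(\cdot-2L)$ with $f_0,g\in C_c^\infty(]-60,60[)$, and $g(\tau)=\tau$ on $[-55,55]$. We choose $f_0$ so that
\begin{equation}\label{e:yprop}
y_\eps=\eps\ \text{ for }|\tau|\le50,\qquad y_\eps\ge\eps\ \text{ for }|\tau|\le54,\qquad y_\eps\ge\tfrac12\ \text{ for }51\le|\tau|\le54 .
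\end{equation}
The derivative of $\int y_\eps^2$ at $\eps=0$ is a constant minus $2M\int g'^2$, and we fix $M$ so that it is negative. Let $\zeta\in C_c^\infty(]-53,53[;[0,1])$ equal $1$ on $[-52,52]$, and fix $R\ge10\|g\|_\infty$ with $R^2\ge\sup_\eps\int y_\eps^2$. The function $E(\eps)=\int(y_\eps^2+R^2\zeta^2)$ satisfies, for some $\eps_0\in\,]0,\frac12]$,
\begin{equation}\label{e:E}
104R^2\le E\le107R^2,\qquad\qquad 0<E(0)-E(\eps)\le C\eps\quad\text{for }0<\eps\le\eps_0 .
\end{equation}
Let $\xi_k=1,1,2,3,5,\dots$ be the Fibonacci numbers and $\varphi$ the golden ratio. Define $P_k:\T\to\mathbb{C}^3$ by
$$z_k=R\,(\varphi^{-k-1}\xi_k)^{1/2}e^{i\xi_k\tau},\qquad z_{k+1}=R\,(\varphi^{-k}\xi_{k+1})^{1/2}e^{i\xi_{k+1}\tau},\qquad z_{k+2}=0 .$$
Since $\xi_k+\varphi\xi_{k+1}=\varphi^{k+1}$, we have $|P_k|=R$. Since $\xi_k$ and $\xi_{k+1}$ are coprime, $P_k$ is an embedding.

\begin{proposition}\label{p:cascade}
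There is $k_0$ such that for every $k\ge k_0$ one can find a length $\ell_k\le C\varphi^{-k/2}$, a function $\Theta_k\in C_c^\infty(]0,1[\times\R^7)$ and a flux $\Phi_k(x,Y)$, $0\le x\le\ell_k$, called the $k$-th step, with the following properties.
\begin{itemize}
\item[(i)] $\Theta_k=0$ for $|z|\le R/2$, and $\|\Theta_k\|_{C^m}\le C_m\varphi^{-k/3}$ for every $m$.
\item[(ii)] $[0,\ell_k]$ is a finite union of intervals. On each of them either $\Phi_k=BY$ with $B\in\{\pm D,\pm D'\}$, or $\Phi_k=DY+\nabla_Y\Theta_k(s(x),Y)$ with $s$ affine.
\item[(iii)] Let $j\ge k_0$ and $|\eps|\le1/2$. Let $\Phi$ be obtained by juxtaposing the steps $j,j+1,\dots$ on $[0,x_*[$. Then $x_*\le1$, and
$$\partial_xY+\partial_\tau\Phi(x,Y)=0,\qquad Y(0)=(y_\eps,\zeta P_j)$$
has a locally Lipschitz solution on $[0,x_*[\times\R$. It is supported in $\{|\tau|\le700\}$ and bounded independently of $j$ and $\eps$.
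\item[(iv)] If $\eps>0$, then $Y$ is Lipschitz up to $x_*$, $Y(x_*)$ is smooth, and $\int|Y(x_*)|^2=E(\eps)$. If $\eps\le0$, then the weak limit $Y(x_*)$ satisfies $\int|Y(x_*)|^2\le7R^2$.
\end{itemize}
\end{proposition}

The proof uses two lemmas. The first is the standard stability estimate for symmetrizable systems. We state it in order to record what the constants depend on.

\begin{lemma}\label{l:stab}
For $0\le x\le\ell$ and $\tau\in\R$ or $\T$ consider $\partial_xY+A(x,Y)\partial_\tau Y=G(Y)$, with $A$ piecewise smooth in $x$. Let $S(Y)$ be symmetric, with $\frac12\le S\le2$ and $SA$ symmetric. Let $\bar Y$ be periodic, or equal to a constant for large $|\tau|$, and solve the system up to an error $\mathcal R\in\bigcap_mL^\infty_xH^m_\tau$. For each $m\ge2$ there is $C$ such that, if $\|\mathcal R\|_{L^\infty H^m}\le1/C$, then the solution with $Y(0)=\bar Y(0)$ exists on $[0,\ell]$ and
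$$\|Y-\bar Y\|_{L^\infty H^m}\le C\|\mathcal R\|_{L^\infty H^m}.$$
The constant depends only on $m$ and on upper bounds for $\ell$, for $A,G,S$ and their $Y$-derivatives, and for $|\partial_\tau^i\bar Y|$, $i\ge1$. The higher Sobolev norms of $Y-\bar Y$ are then bounded in terms of the same quantities and of the higher norms of $\mathcal R$.
\end{lemma}

\begin{proof}
The difference $Z=Y-\bar Y$ solves
$$\partial_xZ+A(Y)\partial_\tau Z=G(Y)-G(\bar Y)-[A(Y)-A(\bar Y)]\partial_\tau\bar Y-\mathcal R .$$
Let $N^2=\sum_{i\le m}\int S(Y)\partial_\tau^iZ\cdot\partial_\tau^iZ$. As long as $\|Z\|_{H^2}\le1$, the usual commutator estimates give $N'\le C(N+\|\mathcal R\|_{H^m})$. No $x$-derivative of $A$ enters. We conclude by Gronwall's lemma, since a local $H^m$ solution can be continued while its Lipschitz norm stays bounded \cite[Chapter 2]{Majda}.
\end{proof}

The second lemma removes a small error exactly. We denote by $T_x=\exp(-xD\partial_\tau)$ the linear evolution of $z$. It translates each component.

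\begin{lemma}\label{l:correct}
Let $P:\T\to\R^6$ be a smooth embedding with mean zero and $|P|=R$, and let $\ell'>0$ be sufficiently small. Let $\tilde P_n\to P$ in $C^\infty$, where $\tilde P_n$ has mean zero and the same $L^2$ norm as $P$. Then for large $n$ there are $\Gamma_n\in C_c^\infty(]0,\ell'[\times\{R/2<|z|<2R\})$, tending to $0$ in every $C^m$, such that
$$\partial_xz+\partial_\tau\big(Dz+\nabla_z\Gamma_n(x,z)\big)=0$$
has a smooth solution with $z(0)=\tilde P_n$ and $z(\ell')=T_{\ell'}P$.
\end{lemma}

\begin{proof}
Take $\ell'$ so small that the curves $T_xP$, $0\le x\le\ell'$, are embedded in $\{R/2<|z|<2R\}$. Let $b(x)$ be smooth, equal to $0$ near $0$ and to $1$ near $\ell'$. Let $Z(x)$ be the positive multiple of $(1-b)\tilde P_n+bP$ which has the $L^2$ norm of $P$, and set $z=T_xZ$. Let $G(x,\cdot)$ be the periodic primitive with mean zero of $-T_x\partial_xZ$. Then $\partial_xz+\partial_\tau(Dz+G)=0$ and
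$$\int_\T G\cdot\partial_\tau z=\int_\T\partial_xZ\cdot Z=0 .$$
Hence $G_0(x,\tau)=\int_0^\tau G\cdot\partial_\tau z$ is periodic. For $v$ in a fixed tubular neighbourhood of $T_xP$, let $\pi=\pi(x,v)\in\T$ be the parameter of the point of $z(x,\cdot)$ nearest to $v$. The function
$$G_0(x,\pi)+G(x,\pi)\cdot\big(v-z(x,\pi)\big)$$
has $v$-gradient $G(x,\tau)$ at $v=z(x,\tau)$. It vanishes for $x$ near $0$ and $\ell'$, and tends to $0$ in $C^\infty$ as $n\to\infty$. We obtain $\Gamma_n$ by multiplying it with a fixed cut-off function.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:cascade}]
Fix a large $k$ and set $c=\varphi^{-k/2}$ and $K=k(k+1)$. Relabel $(z_k,z_{k+1},z_{k+2})$ as $(z_1,z_2,z_3)$ and put $(\omega_1,\omega_2,\omega_3)=(\xi_k,\xi_{k+1},\xi_{k+2})$, so that $\omega_1+\omega_2=\omega_3$. All estimates are uniform in $\eps$.

\medskip
\emph{Step 1: an exact interaction.} Let $\Psi(z)=\beta_R(|z|)\,\mathrm{Im}(\bar z_1\bar z_2z_3)$, where $\beta_R\in C^\infty_c(]R/2,2R[)$ equals $1$ near $R$. On $\{|z|=R\}$ we have $\nabla\Psi=(-i\bar z_2z_3,-i\bar z_1z_3,iz_1z_2)$. Therefore $z_j=r_j(x)e^{i\omega_j\tau}$, with $r$ real and $|r|=R$, solves $\partial_xz+c\,\partial_\tau\nabla\Psi(z)=0$ provided
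\begin{equation}\label{e:ode}
r_1'=-c\,\omega_1r_2r_3,\qquad r_2'=-c\,\omega_2r_1r_3,\qquad r_3'=c\,\omega_3r_1r_2 .
\end{equation}
Let $m_0=R^2\varphi^{-k-1}$. The solution starting at $P_k$ is
$$r_1=\sqrt{m_0\omega_1}\cos\vartheta,\qquad r_2=\sqrt{m_0\omega_2(\varphi-\sin^2\vartheta)},\qquad r_3=\sqrt{m_0\omega_3}\sin\vartheta,$$
where $\vartheta'=c\sqrt{\omega_1\omega_3}\,r_2$ and $\vartheta(0)=0$. As $r_2$ is bounded below independently of $k$, the angle $\vartheta$ reaches $\pi/2$ at some $x=\ell\le C/(c\xi_k)\le C\varphi^{-k/2}$. Because $\varphi-1=\varphi^{-1}$, the solution there is exactly $P_{k+1}$.

\medskip
\emph{Step 2: the threshold.} Let $\chi:\R\to[0,1]$ be smooth, with $\chi=1$ on $]-\infty,\frac13]$ and $\chi=0$ on $[\frac23,\infty[$. Set
$$v=K\Big(y-\frac1{k+1}\Big),\qquad \bar v(\tau)=K\Big(y_\eps(\tau)-\frac1{k+1}\Big),\qquad\chi_k(y)=\beta(y)\chi(v).$$
We claim that the problem
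\begin{equation}\label{e:model}
\partial_xY+\partial_\tau\big(\gamma\,y\,e_y+c\,\nabla(\chi_k\Psi)(Y)\big)=0,\qquad Y(0)=(y_\eps,\zeta P_k),
\end{equation}
has a smooth solution on $[0,\ell]$, with $|z|\le2R$ and $\sup|v-\bar v|\to0$ as $k\to\infty$.

Write $z_j=A_je^{i\omega_j\tau}$. Since $\Psi$ is invariant under these rotations, \eqref{e:model} becomes
$$\partial_x(y,A)+J(y,A)\,\partial_\tau(y,A)=-c\,\chi_k(y)\big(0,(i\omega_j\nabla_j\Psi(A))_j\big),$$
where $J=\gamma\,e_y\otimes e_y+cD^2(\chi_k\Psi)$. We pass to the unknowns $(v,A)$ and the variables $\hat x=c\xi_kx$, $\hat\tau=K\tau$. The interval of evolution now has bounded length, and the source term is bounded with all its derivatives, uniformly in $k$. The coefficient of $\partial_{\hat\tau}$ is $\delta\,\mathcal KJ\mathcal K^{-1}$, where $\mathcal K=\mathrm{diag}(K,\Id)$ and $\delta=K/(c\xi_k)$.

As a function of $(v,A)$ we have $J=\gamma\,e_y\otimes e_y+O(cK^2)$ in every $C^m$. So $\mathcal KJ\mathcal K^{-1}$ is bounded in every $C^m$, and $J$ has a simple eigenvalue near $\gamma$ with unit eigenvector $e=e_y+O(cK^2)$. Since $e\otimes e$ commutes with $J$, the matrix
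$$S=\mathcal K^{-1}\big(\Id+(K^2-1)\,e\otimes e\big)\mathcal K^{-1}=\Id+O(cK^4)$$
symmetrizes $\mathcal KJ\mathcal K^{-1}$. This is the purpose of the term $\gamma ye_y$.

Now take as approximate solution $\bar v$ and $\bar A=\zeta\,r\big(x\chi_k(y_\eps)\big)$. By \eqref{e:yprop}, $\zeta\in\{0,1\}$ wherever $\chi_k(y_\eps)\ne0$. Hence, by \eqref{e:ode}, this pair solves the system with $\delta$ replaced by $0$. Its $\hat\tau$-derivatives of positive order are uniformly bounded, and are supported in an interval of length $O(K)$. The error is thus $O(\delta\sqrt K)$ in every $H^m$. This tends to $0$, and Lemma \ref{l:stab} proves the claim.

\medskip
\emph{Step 3: definition of the step.} The system \eqref{e:model} is not strictly hyperbolic, but its flux is the average of
$$\Phi^+=DY+2c\,\nabla(\chi_k\Psi),\qquad\Phi^-=-D'Y .$$
Divide $[0,\ell]$ into $2n$ equal intervals and use $\Phi^+$ and $\Phi^-$ alternately. Let $b_n(x)=O(1/n)$ be the primitive, vanishing at $0$, of the corresponding sign $\pm1$. If $Y$ solves \eqref{e:model}, then $Y-\frac12b_n\partial_\tau(\Phi^+-\Phi^-)(Y)$ solves the alternating system up to an error $O(1/n)$ in every $H^m$. Here $k$ is fixed. By Lemma \ref{l:stab}, the solutions of the alternating system exist for large $n$ and converge to $Y$ in every $L^\infty H^m$.

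The same argument applies to the periodic solution of Step 1, with $\chi_k$ replaced by $1$. The periodic alternating problem therefore carries $P_k$ to a curve $\tilde P_n$, and $\tilde P_n\to P_{k+1}$ in $C^\infty$. It preserves the mean and the $L^2$ norm. Let $\ell'\le\ell$ and $\Gamma_n$ be given by Lemma \ref{l:correct} with $P=P_{k+1}$. The $k$-th step consists of
\begin{itemize}
\item the $2n$ alternating intervals;
\item the fluxes $D'Y$ and $-DY$, each on an interval of length $\ell/2$;
\item the fluxes $DY+\nabla(\chi_k\Gamma_n)$ and $-DY$, each on an interval of length $\ell'$.
\end{itemize}
Thus $\ell_k\le4\ell$. With a fixed $b\in C_c^\infty(]0,\frac12[)$ such that $b(\frac14)=1$, put
$$\Theta_k(s,Y)=\chi_k(y)\big[2c\,b(s)\Psi(z)+\Gamma_n\big(\ell'(4s-2),z\big)\big].$$
We take $n$ so large that the term containing $\Gamma_n$ has $C^k$ norm at most $\varphi^{-k}$. Then (i) and (ii) hold.

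On the interval carrying $\Gamma_n$ we use Lemma \ref{l:stab} once more, comparing with the flux $DY$. For $k\ge k_0$ and $n=n(k)$ large we obtain a solution $\tilde Y$ through the whole step, smooth in $\tau$, with
\begin{equation}\label{e:tilde}
\tilde Y(0)=(y_\eps,\zeta P_k),\qquad|\tilde Y|\le C,\qquad|\tilde v-\bar v|\le10^{-2}.
\end{equation}

By the \emph{free evolution} we mean the evolution through the step with $\Theta_k$ replaced by $0$. It translates each component by less than $\ell_k$, and it is the identity at $x=\ell_k$. We enlarge $k_0$ so that $\sum_{k\ge k_0}\ell_k\le\frac14$, all speeds are less than $1$, and $\bar v$ varies by less than $10^{-2}$ over distances $2\ell_k$. Uniqueness of smooth solutions in domains of dependence gives two facts.
\begin{itemize}
\item[(A)] If $|\tau|\ge53$ or $\bar v(\tau)\ge\frac45$, then $\tilde Y(\cdot,\tau)$ is given by the free evolution. Indeed, in the domain of dependence the free evolution has $z=0$ or $v>\frac23$, so it is an exact solution.
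\item[(B)] If $|\tau|\le53$ and $\bar v(\tau)\le\frac15$, then $\tilde Y(\ell_k,\tau)=(y_\eps,P_{k+1})(\tau)$. Indeed $|\tau|\le51$, and in the domain of dependence $\zeta=1$ and $\chi_k=1$ near the freely evolving $y_\eps$. Together with the periodic solution for $z$, the latter is therefore an exact solution there.
\end{itemize}

\medskip
\emph{Step 4: iteration.} We show by induction on $k\ge j$ that the state at the entrance of the $k$-th step has the form $Y_k=(y_\eps,\zeta P_k)+Z_k$, where $Z_k$ is smooth and
\begin{equation}\label{e:ind}
\supp Z_k\subset\{|\tau|\le53,\ y_\eps\ge\tfrac1k\},\qquad Y_k\cdot e_y\ge\min\{y_\eps,\tfrac1k\}.
\end{equation}
For $k=j$ we have $Z_j=0$. Given \eqref{e:ind}, let $Y$ be the sum of $\tilde Y$ and the free evolution of $Z_k$. Within distance $\ell_k$ of $\supp Z_k$ we have $\bar v\ge0.99$. There $Y$ is, by (A), the free evolution of $Y_k$, and by \eqref{e:ind} it satisfies $v>\frac23$. Elsewhere $Y=\tilde Y$. Hence $Y$ is an exact solution.

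At the exit of the step we distinguish three cases. At the points in (A) we have $Y_{k+1}=Y_k$. At the points in (B) we have $Z_{k+1}=0$. At the remaining points $Y_{k+1}=\tilde Y(\ell_k)$, whose $y$-component exceeds $\frac1{k+1}$ by \eqref{e:tilde}. This proves \eqref{e:ind} for $k+1$. At each point $Y_{k+1}$ equals $Y_k$ or $\tilde Y(\ell_k)$, so the bounds do not deteriorate and (iii) follows.

Since $\Phi$ is a gradient, $\int|Y|^2\,d\tau=E(\eps)$ for $x<x_*$. If $\eps>0$ and $k\ge1/\eps$, then by \eqref{e:yprop} every $\tau$ falls under (A). All these steps act by the free evolution and return the same smooth state, which gives the first half of (iv). If $\eps\le0$, then $Y_k=(\eps,P_k)$ on $[-50,50]$ for all $k$, and $P_k\rightharpoonup0$. By lower semicontinuity $\int|Y(x_*)|^2\le E(\eps)-100R^2\le7R^2$.
\end{proof}

\section{The system and the initial datum}\label{s:constr}

\subsection{Detectors and gates}
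A \emph{detector} is a $B_1$-layer followed by a $D$-layer and a $B_2$-layer. It turns an arbitrary $\sigma$-wave into a single number.

\begin{lemma}\label{l:det}
The lengths of the three layers and constants $L_0\le C_0$ can be chosen so that the following holds. For every $s^*\in[0,1]$ there is a profile $I_{s^*}\in C_c^\infty(\R;\R^8)$, whose only nonzero components are $y$ and $z^1$, with this property. Let $\sigma(\tau)$ be measurable and supported in $[-1,1]$, let $s=\int h(\sigma)$, and let $0<p\le1/(10C_0)$. Then the equation in \eqref{e:L} has a solution $(\sigma,V')$ through the detector, with $V'=pI_{s^*}$ at the entrance and
$$y(\tau)=p\,y_{s^*-s}(\tau+L_0)\quad\text{at the exit.}$$
Moreover $W'$ is Lipschitz and supported in $\{|\tau|\le C_0\}$, $|V'|\le C_0p$ and $|z|\le4\|g\|_\infty p$.
\end{lemma}

\begin{proof}
Note that $0\le s\le8\kappa\le1$. Choose the first and the last layer so that the two eigencomponents in the rotated plane undergo a relative shift $L$. For waves which stay away from $[-1,1]$ these layers act linearly. Up to translations and fixed signs, the first maps $(w,z^1)=(0,G)$ to $\frac12\big(G-G(\cdot-L),\,G+G(\cdot-L)\big)$, and the last has the output
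$$y_{out}=\tfrac12\big[y+y(\cdot-L)\big]+\tfrac12\big[w-w(\cdot-L)\big].$$
Take for $z^1$ a translate of $\pm4g(\cdot+s^*)$, so far to the right that $(w,z^1)$ is supported in $\{\tau>1\}$ throughout the first layer. In the second layer use \eqref{e:theta}. We make this layer so long that $w$ crosses $[-1,1]$, with delay $s$, and ends up far to the left. Finally take for $y$ a translate of $2f$ which enters the last layer in the position prescribed, relative to $w$, by \eqref{e:y}. Then $(w,y)$ is supported in $\{\tau<-1\}$ throughout the last layer, and the output is \eqref{e:y} with $\eps=s^*-s$.
\end{proof}

A \emph{gate of order $j$} consists of the steps $j,j+1,\dots$ of Proposition \ref{p:cascade}, a $D$-layer of length $1$, and an $H$-layer. The latter is so long that any two eigencomponents undergo a relative shift greater than $2000$. We enlarge $C_0$ so that it bounds the lengths of detectors and gates, and also $|\tau|$ on the domain of influence of $[-700,700]$ through a gate.

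\subsection{Scales}
We use a small $p$, a large integer $k_*\ge k_0$ and a small $\rho$, chosen in this order. For $n\ge1$ set
$$p_n=p^n,\qquad k_n=k_*+n^2,\qquad\rho_n=\rho^n,\qquad x_n=10^{-4n},\qquad r_n=x_{2n+2}.$$
We take $\rho$ so small that $4C_0\rho_{n+1}\le\rho_n$ and $10C_0\rho_n\le r_{n+1}$ for all $n$.

For $k\ge k_n$ choose disjoint intervals $]a_{n,k},a_{n,k}+l_{n,k}[\,\subset\,]0,\frac14[$ with $l_{n,k}=2^{-n-2}/(k(k+1))$. Define
\begin{equation}\label{e:Pi}
\Pi(a,W)=\Pi_0(a,W)+\sum_{n\ge1}\sum_{k\ge k_n}p_n^2\,\Theta_k\Big(\frac{a-a_{n,k}}{l_{n,k}},\frac{(y,z)}{p_n}\Big).
\end{equation}
The terms of the sum have disjoint supports, and $C^m$ norms at most $C_m\varphi^{-k/3}(l_{n,k}p_n)^{-m}$. Since $n\le\sqrt k$, these norms tend to $0$ as $k\to\infty$, uniformly in $n$. So the sum is smooth with bounded derivatives, and it is small in $C^2$ if $k_*$ is large. Thus (P) holds. Through \eqref{e:system} this defines $F$ and $\eta$, and Lemma \ref{l:structure} gives Theorem \ref{t:main}(a).

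\subsection{The datum}
The $n$-th detector is a detector contracted by the factor $\rho_n$ and beginning at $x_{2n+1}$. The $n$-th gate is a gate of order $k_n$, contracted by $\rho_n$ and beginning at $x_{2n}$. In it, $\Theta_k(s,\cdot)$ is replaced by $p_n^2\Theta_k(s,\cdot/p_n)$, which is achieved by letting $a_0=a_{n,k}+l_{n,k}s$. Hence the solutions of Proposition \ref{p:cascade}, contracted by $\rho_n$ and multiplied by $p_n$, solve \eqref{e:L} there with $\sigma=w=0$. Outside the detectors and the gates we set $a_0=0$. The $D$-layers between them will be called \emph{gaps}.

Let $x_n'$ be the right endpoint of the $n$-th detector. Define $\tau_n$ by
$$\tau_n=\tau_{n+1}-L_0\rho_n+d\,(x_{2n}-x'_n),\qquad\lim_{n\to\infty}\tau_n=0 .$$
Then $|\tau_n-d\,x_{2n}|\le x_{2n+1}$. Set also
$$\mu_n^*=\kappa\,p_n^2\rho_nE(0)/8,\qquad s_n^*=\mu_{n+1}^*/\rho_n\in[0,1].$$
We want to deliver the following \emph{inputs} at the entrances of the $n$-th detector and of the $n$-th gate:
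\begin{equation}\label{e:inputs}
V'=p_nI_{s_n^*}\Big(\frac{\tau-\tau_{n+1}}{\rho_n}\Big)\ \text{ at }x_{2n+1},\qquad z=p_n(\zeta P_{k_n})\Big(\frac{\tau-\tau_n}{\rho_n}\Big)\ \text{ at }x_{2n}.
\end{equation}
Transport each of their components backwards along the lines $\tau-d_ix=\mathrm{const}$. The line through $(x_j,\tau)$ meets $\{t=0\}=\{\tau=-x\}$ at $x=(d_ix_j-\tau)/(1+d_i)$. For the first input $d_i\ge d$ and $|\tau|\le10^{-3}x_j$. For the second $d_i\ge2d$ and $|\tau-d\,x_j|\le10^{-3}x_j$. In both cases the point lies in the gap immediately preceding $x_j$.

This defines $V_0$ in the gaps, and we put $V_0=0$ elsewhere. The datum is
$$U_0=\big(a_0,(\Id+D)V_0\big).$$
It is bounded and supported in $[0,1]$.

\section{Proof of Theorem \ref{t:main}}\label{s:proof}

\subsection{Non-existence}
Suppose that $U$ is an entropy solution whose datum coincides with $U_0$ near $0$. We make no assumption on its behaviour near the origin. Throughout, $n$ is so large that the regions considered lie in $\{t<T\}$ and in the range of $x$ where the data coincide.

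\medskip
\emph{Step 1: the gaps.} The function $\eta_0=\eta-\Lambda a^2$ satisfies $\partial_t\eta_0+\partial_xq\le0$ and $q/2\le\eta_0\le2q$. It vanishes initially on some interval $]-r,0[$. Integrating over $\{-r+2t<x<t/2\}$ and reducing $T$, we find
\begin{equation}\label{e:cone}
V=0\quad\text{ for }\ \tau>x>0 .
\end{equation}
Let $]x',x_j[$ be a gap, so that $x'\le2\cdot10^{-4}x_j$. In it $\sigma,y,z^i$ are constant along their characteristic lines. Followed backwards, such a line either meets $\{t=0\}$ within the gap or reaches $\{x=x'\}$. In the latter case it carries the value $0$ unless it arrives at a point with $|\tau|\le x'$, by \eqref{e:cone}.

These eight components conserve their squares exactly. So $e=q-\frac12(\sigma^2+y^2+|z|^2)$ satisfies
$$\partial_xe-\tfrac d2\,\partial_\tau\theta^2\le0,\qquad w^2/4\le e\le\theta^2 .$$
Integrating over $\{\tau>x'-\frac d2(x-x')\}$ and using \eqref{e:cone}, we see that $w=0$ on this set. Altogether, for $x$ close to $x_j$ and $|\tau|\le x_j$:
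\begin{itemize}
\item[(G)] $w=0$ for $\tau>-4\cdot10^{-3}x_j$. Each of the other components is the sum of its input \eqref{e:inputs}, if it has one, and of a function supported in $\{|\tau-d_ix_j|\le4\cdot10^{-4}x_j\}$.
\end{itemize}

\medskip
\emph{Step 2: the output of a gate is isolated.} Just before the $n$-th detector, (G) shows that $V'$ equals its input on $\{|\tau-\tau_{n+1}|\le10r_n\}$. We know nothing about $\sigma$ there. However, Lemma \ref{l:ws}(ii) applies with $\bar W'=0$. It shows that, just after the detector,
$$V'=0\quad\text{ for }\ 2C_0\rho_n<|\tau-\tau_{n+1}|\le9r_n .$$
The component $y$ is transported through the next gap. Using (G) for the other components, we conclude that just before the $n$-th gate the following holds on $\{|\tau-\tau_n|\le8r_n\}$: $\sigma=w=0$, $z$ equals its input, and $y=0$ for $|\tau-\tau_n|>3C_0\rho_n$. By Lemma \ref{l:ws}(i) with $\bar V=0$,
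\begin{equation}\label{e:annulus}
V=0\quad\text{ for }\ 4C_0\rho_n<|\tau-\tau_n|\le7r_n
\end{equation}
just after the gate. In the following gap and detector $\sigma$ depends only on $\tau$, and we define
$$\mu_n=\int_{|\tau-\tau_n|\le7r_n}h(\sigma)\,d\tau,\qquad\qquad\eps_n=\frac{\mu^*_{n+1}-\mu_{n+1}}{\rho_n}.$$
Since $h$ is bounded, \eqref{e:annulus} gives $\mu_n\le C\rho_n$. For small $\rho$ we therefore have
\begin{equation}\label{e:apriori}
|\eps_n|\le C\rho\le\eps_0 .
\end{equation}

\medskip
\emph{Step 3: the input of a gate is determined by $\eps_n$.} Consider the $n$-th detector on the window $\{|\tau-\tau_{n+1}|\le7r_{n+1}\}$. By \eqref{e:annulus} for $n+1$, $\sigma$ vanishes there for $|\tau-\tau_{n+1}|>\rho_n$. After rescaling we are in the situation of Lemma \ref{l:det}, with $s=\mu_{n+1}/\rho_n$ and $s^*=s_n^*$. By Lemma \ref{l:ws}(ii), $V$ is the solution constructed there. Together with Step 2 and the definition of $\tau_n$, this shows that at the entrance of the $n$-th gate
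\begin{equation}\label{e:entrance}
V=p_n\big(0,0,y_{\eps_n},\zeta P_{k_n}\big)\Big(\frac{\tau-\tau_n}{\rho_n}\Big)\qquad\text{for }|\tau-\tau_n|\le8r_n .
\end{equation}

\medskip
\emph{Step 4: the action of the gate.} Let $Y$ be the solution of Proposition \ref{p:cascade} with $j=k_n$ and $\eps=\eps_n$. By Lemma \ref{l:ws}(i), $V$ coincides with the rescaled $(0,0,Y)$ in the trapezoid over \eqref{e:entrance}, up to the accumulation point of the steps.

If $\eps_n>0$, then $(0,0,Y)$ continues as a Lipschitz solution through the two remaining layers. These act linearly because $w=0$, and Lemma \ref{l:ws}(i) still applies. At the end of the $H$-layer the components along $b_1,\dots,b_8$ have disjoint supports. Hence exactly one eighth of $\int|V|^2$ is carried by $\sigma$. Since $|\sigma|\le1$, we obtain
$$\mu_n=\kappa\,p_n^2\rho_nE(\eps_n)/8 .$$
By \eqref{e:E} and \eqref{e:apriori}, for small $\rho$,
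\begin{equation}\label{e:rule1}
\eps_n>0\quad\Longrightarrow\quad0<\eps_{n-1}\le\eps_n/2 .
\end{equation}

If $\eps_n\le0$, then by weak continuity $V$ equals the rescaled $(0,0,Y(x_*))$ at the accumulation point. In the $D$-layer which follows, $\sigma$ remains $0$. So $W=V$, the equation is linear with constant coefficients, and $V$ is obtained by translating the components of this trace. In particular the entropy lost in the cascade does not reappear: on the sections of the trapezoid in this layer, $\int q(V)\le\frac72R^2p_n^2\rho_n$. We do not know $V$ in the $H$-layer, but the entropy inequality carries this bound across it. As $h(\sigma)\le\kappa\sigma^2\le2\kappa q(V)$, we get $\mu_n\le7\kappa R^2p_n^2\rho_n$. On the other hand $\mu_n^*\ge13\kappa R^2p_n^2\rho_n$ by \eqref{e:E}. Hence
\begin{equation}\label{e:rule2}
\eps_n\le0\quad\Longrightarrow\quad\eps_{n-1}>0 .
\end{equation}

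By \eqref{e:rule1} and \eqref{e:rule2}, $\eps_n>0$ for all large $n$. But then \eqref{e:rule1} and \eqref{e:apriori} give $\eps_n\le2^{-m}\eps_{n+m}\le2^{-m}\eps_0$ for every $m$. This contradiction proves (c).

\subsection{The measure-valued solution}
Let $U_0^N$ be obtained from $U_0$ by keeping $a_0$ and omitting the inputs \eqref{e:inputs} with $n>N$. Then $\|U_0^N-U_0\|_\infty\le Cp^N$. We construct a solution $V$ of \eqref{e:L} from left to right, setting $V=0$ up to the gap which precedes the $N$-th detector. We check inductively that $V$ is Lipschitz and small, and that at the exit $x'$ of each detector or gate it is smooth in $\tau$ and supported in $\{|\tau|<x'\}$.

In a gap, and to the right of the gate with $n=1$, the solution is given by linear transport and by \eqref{e:theta}. The arguments of Steps 1--4 apply to the part already constructed. Since now $\mu_{N+1}=0$, we have $\eps_N>0$, and by \eqref{e:rule1} every gate receives a positive $\eps_n$.

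At the entrance of a detector or gate we split $V$ into a \emph{working part} and a \emph{remainder}. For a detector the working part consists of $\sigma$ and the input. For a gate it is \eqref{e:entrance}. It is continued as a Lipschitz solution by Lemma \ref{l:det} and by Step 4, respectively. By (G) and Step 2, the support of the remainder is separated from that of the working part by more than twice the length of the device. It is therefore enough to continue the remainder on its own.

In a detector the remainder has $\sigma=0$, so it evolves linearly. In a gate, (G) shows that the support of its $w$-component is separated in the same way from the supports of the other components. All the matrices used in a gate have $e_w$ as an eigenvector. Thus the linear evolution satisfies $\sigma w=0$. By Proposition \ref{p:cascade}(i), it is an exact solution in the $n$-th gate provided
\begin{equation}\label{e:small}
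|z|\le Rp_n/2\quad\text{ during the steps.}
\end{equation}

It remains to control the amplitudes. Diagonal linear layers only translate components. Hence a gap, or the linear evolution through a device, multiplies the supremum norm by at most an absolute constant. If $M_n$ denotes $\sup|V|$ at the exit of the $n$-th gate, we get $M_n\le C(M_{n+1}+p_n)$, with $M_{N+1}=0$ and $C$ independent of $p$, $k_*$, $\rho$ and $N$. For $p\le1/(2C)$ this yields $M_n\le2Cp_n$. The $z$-component of the remainder during the steps of the $n$-th gate is then at most $4\|g\|_\infty p_n+C'p_{n+1}$, where the first term accounts for the waves left by the $n$-th detector. Since $R\ge10\|g\|_\infty$, \eqref{e:small} holds for small $p$. So does $|V|\le1/2$, which was needed in Section \ref{s:linear}. This completes the induction.

Let $U^N$ be given by \eqref{e:system}. It is a global weak solution with datum $U_0^N$, and it is bounded uniformly in $N$. As $V$ is Lipschitz and $a$ is independent of $t$, the chain rule gives the entropy equality. A subsequence of $U^N$ generates a Young measure $\nu$ with uniformly bounded support. The data converge uniformly, so we may pass to the limit in both relations of Definition \ref{d:sol}. Thus $\nu$ is a bounded admissible measure-valued solution with datum $U_0$, which proves (b). \qed

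\end{document}
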